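\documentclass{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\stopp}{\par\rightline{$\blacksquare$}\medskip}

\begin{document}
\title{Bi-Lipschitz equivalence of Riemannian manifolds\\ without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Definitions and main statements}

Let $M$ be a complete surface homeomorphic to the plane, and let $\omega^+$, $\omega^-$ be the positive and negative parts of its total curvature. By a theorem of M.~Bonk and U.~Lang \cite{BL}, valid for all Alexandrov surfaces (surfaces of bounded integral curvature), the conditions $\omega^+<2\pi$ and $\omega^-<\infty$ imply
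\begin{equation}\label{BL}
d_L(M,\R^2)\le\frac12\ln\frac{2\pi+\omega^-}{2\pi-\omega^+}.
\end{equation}
Here the Lipschitz distance $d_L(X,Y)$ is the infimum of $\ln L$ over all $L$-bi-Lipschitz homeomorphisms $X\to Y$.

A.~Belenkiy and Yu.~Burago \cite{BeB} treated surfaces of other topological types. Burago \cite{Bur} then bounded the distance between two closed surfaces by finitely many geometric quantities, total curvature among them. In higher dimensions the classical bounds come from finiteness and convergence theorems such as \cite{Ch} and \cite{AC}, which also assume curvature bounds. If only the injectivity radius and the volume are bounded, there is the theorem of Grove, Petersen and Wu \cite{GPW} on finiteness of topological types, but it gives no control of the metric.

In this paper we bound the Lipschitz distance with no assumption on curvature. For surfaces it is enough to bound the area and the injectivity radius. In arbitrary dimension it is enough to bound the volume and the convexity radius. The two cases need different methods.

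All Riemannian manifolds are smooth, connected, complete and without boundary. We write $|xy|$ for the distance, $d_q$ for the distance function from $q$, and $B(x,r)$ for an open ball. For the convexity radius, $\conv M\ge r$ means that $\inj M\ge2r$ and each $d_q$ is convex on $B(q,r)$; compare \cite{Di}.

\begin{theorem}\label{closed}
Let $\mathcal M$ be one of the following classes of closed manifolds:

{\rm (a)} surfaces with $\inj M\ge1$ and area at most $V$;

{\rm (b)} $n$-manifolds with $\conv M\ge1$ and volume at most $V$.

\noindent Then $\mathcal M$ contains finitely many bi-Lipschitz types, and
$$d_L(M_1,M_2)\le C(n,V)$$
for any two diffeomorphic manifolds $M_1,M_2\in\mathcal M$. If $M_i\in\mathcal M$ converge to a space $Y$ in the Gromov--Hausdorff sense, then $\limsup d_L(M_i,Y)<\infty$. In particular, $Y$ is a Lipschitz manifold.
\end{theorem}

\begin{rem}{\rm
For $n\ne4$ one may replace ``diffeomorphic'' by ``homeomorphic'', because Lipschitz structures are then unique \cite{Sul}, \cite{TV}. For $n=4$ one may not \cite{DS}.}
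\end{rem}

The next two theorems concern open manifolds. In the first, area growth takes the place of total curvature in (\ref{BL}).

\begin{theorem}\label{plane}
Let $M$ be a simply connected surface without conjugate points, and let $\Theta=\liminf_{r\to\infty}\vol B(p,r)/\pi r^2$. Then $M$ is bi-Lipschitz equivalent to $\R^2$ if and only if $\Theta<\infty$. In this case, for every $\beta\in(0,1)$,
\begin{equation}\label{est}
\frac14\ln\Theta\le d_L(M,\R^2)\le\frac12\ln\frac{\Theta+\beta}{1-\beta}+\frac1{16}\ln\Big(1+\frac{\Theta-1}{\beta}\Big).
\end{equation}
\end{theorem}

Taking $\beta=\frac12$ gives $d_L\le\frac9{16}\ln(2\Theta+1)$. Smoothed cones show that $\frac9{16}$ cannot be replaced by a number less than $\frac12$. For $\Theta$ close to $1$, taking $\beta=\sqrt{\Theta-1}$ gives $d_L=O(\sqrt{\Theta-1})$. This is a stable form of the theorem of Bangert and Emmerich \cite{BE}, which says that $\Theta\ge1$, with equality only for the flat plane.

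\begin{theorem}\label{focal}
Let $M$ be a simply connected $n$-manifold without focal points. If $\liminf_{r\to\infty}r^{-n}\vol B(p,r)\le V$, then $d_L(M,\R^n)\le C(n,V)$.
\end{theorem}

Theorems \ref{closed} and \ref{focal} follow from a local statement, in which convexity can be relaxed. Let $\mu$ be a nondecreasing function with $\mu(t)\to0$ as $t\to0$. Call $M$ {\em $\mu$-convex} if $\inj M\ge4$ and
$$(d_q\circ\gamma)'(t)\ge(d_q\circ\gamma)'(0)-\mu(t)$$
for every $q$ and every unit speed geodesic $\gamma\colon[0,t]\to\{\frac12\le d_q\le\frac32\}$. If $\conv M\ge2$, this holds with $\mu=0$.

\begin{theorem}\label{local}
Let $M$ be an $n$-manifold with $\inj M\ge4$ and $\vol B(p,2)\le V$. Suppose that $n=2$ or that $M$ is $\mu$-convex. Then $B(p,c)$ is $L$-bi-Lipschitz equivalent to an open subset of $\R^n$. The constants $c>0$ and $L$ depend only on $V$ in the first case, and only on $n,V,\mu$ in the second.
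\end{theorem}

\begin{rem}{\rm
These hypotheses bound the curvature neither pointwise nor in the mean. For example, take the rotationally symmetric plane of curvature $-1+\lambda^{1/4}\chi(r)\cos\lambda r$, where $\chi$ is a bump function on $(1,2)$. By van der Corput's lemma, the second term has integral $O(\lambda^{-1/4})$ over every geodesic segment. So the convexity radius stays above $1$ as $\lambda\to\infty$, while $\omega^+$ and $\omega^-$ of the disk $r\le2$ tend to infinity.}
\end{rem}

The closest earlier results in higher dimensions assume an upper curvature bound. In that setting Lytchak and Nagano \cite{LN2} proved topological stability, and Nagano \cite{Nag} obtained a bi-Lipschitz homeomorphism with $\R^n$ when the Tits boundary is close to the round sphere.

\medskip
{\bf Sketch of the proof.} On a surface we average the index form over all geodesics, as E.~Hopf did \cite{Hopf}; the relation with area growth is that of \cite{BE}. This writes the curvature as a negative measure plus the divergence of a square integrable field. An obstacle problem then gives a bounded conformal factor after which (\ref{BL}) applies. The idea of splitting a Sobolev function into a bounded part and a logarithmic potential is due to Bonk, Heinonen and Saksman \cite{BHS}.

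In higher dimensions we embed a ball into a Banach space by distance functions, as is done in \cite{LN1}. The slope of one distance function along the gradient line of another is almost monotone. This gives a monotone quantity without any comparison theorem, and it is constant only on cones. If there are no uniform charts, we choose a worst sequence whose limit cone has the least value of this quantity. Where the value is smaller, charts exist by minimality. Where it is almost the same, the manifold is close to a translate of the cone, and one shear of the Banach space aligns all these translates. We then glue the charts by Sullivan's deformation theorem. The induction over level sets and the gluing follow the pattern of Perelman's stability theorem \cite{Kap}, and the stopping scale is modelled on neck regions \cite{JN}.

\section{Embeddings close to the identity}

In this section all sets lie in an ambient metric space, and their closed bounded parts are compact. An {\em $L$-chart} of a set is an $L$-bi-Lipschitz homeomorphism onto an open subset of $\R^m$. An open embedding is {\em LIP} if it is bi-Lipschitz near each point, and {\em $L$-LIP} if it is $L$-bi-Lipschitz near each point.

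If $\chi$ is an $L$-chart of $X\cap B(x,r)$, where $x\in X$, then
\begin{equation}\label{ball}
\chi(X\cap B(x,r))\supset B(\chi(x),r/L),
\end{equation}
because the image is open and closed in this Euclidean ball. Hence a limit of $L$-charts of balls is an $L$-chart on any smaller ball.

We use two theorems of Lipschitz topology. Both hold in every dimension.

\medskip
{\bf Deformation theorem} (\cite{Sul}; \cite[Section 3]{TV}). {\em Let $K\subset\R^m$ be a compact set of diameter at most $1$, let $U$ be its open $\tau$-neighborhood, and let $\delta>0$. There is $\ep=\ep(m,\tau,\delta)>0$ such that every $L$-LIP embedding $U\to\R^m$ moving points by at most $\ep$ agrees on $K$ with an $L'$-bi-Lipschitz homeomorphism of $\R^m$ that is supported in $U$ and moves points by at most $\delta$. Here $L'=L'(m,\tau,\delta,L)$.}

\medskip
The constants can be taken independent of $K$: after replacing $K$ and $U$ by unions of cubes of a fixed grid, only finitely many pairs remain up to translation. It is essential that $\ep$ does not depend on $L$.

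\medskip
{\bf Schoenflies theorem} (\cite[Section 7]{LV}). {\em Let $e$ be a LIP embedding into $\R^m$, $m\ge2$, of a neighborhood of a round sphere $S\subset\R^m$. Then $e|_S$ extends to a bi-Lipschitz map of the closed ball bounded by $S$ onto the closure of the bounded component of $\R^m\setminus e(S)$.}

\begin{lemma}\label{glue}
Given $m$, $A$ and $\delta>0$, there are $\ep>0$ and, for each $L$, a number $L'$ with the following property. Let $X,Y$ be two sets, and let $\rho\ge0$ be a $1$-Lipschitz function on the ambient space, positive on a set $S\subset Y$. Suppose that for each $y\in S$ the set $Y\cap B(y,\rho(y)/2)$ has

{\rm (i)} an $A$-chart;

{\rm (ii)} an $L$-LIP embedding $\psi_y$ into $X$ that moves points by at most $\ep\rho(y)$ and whose image contains $X\cap B(y,\rho(y)/4)$.

\noindent Then some neighborhood of $S$ in $Y$ has an $L'$-LIP embedding $\psi$ into $X$ that moves each point $w$ by at most $\delta\rho(w)$. Its image contains $X\cap B(y,\rho(y)/1000)$ for all $y\in S$.
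\end{lemma}

{\bf Proof.} Choose a maximal family of points $y_a\in S$ with $|y_ay_b|\ge10^{-3}\min\{\rho_a,\rho_b\}$, where $\rho_a=\rho(y_a)$. Put $B_a(t)=Y\cap B(y_a,t\rho_a)$ and $\psi_a=\psi_{y_a}$. If $B_a(\frac1{10})$ meets $B_b(\frac1{10})$, then $\frac9{11}\le\rho_b/\rho_a\le\frac{11}9$. By (i), we can therefore color the indices with $N=N(m,A)$ colors so that the sets $B_a(\frac1{10})$ of one color are disjoint.

Let $U_j(t)$ be the union of the sets $B_a(t)$ of the first $j$ colors, and let $t_j=\frac1{20}-\frac j{40N}$. We construct inductively $L_j$-LIP embeddings $\psi^j\colon U_j(t_j)\to X$ moving each $w$ by at most $\ep_j\rho(w)$. We take $\ep_N\le\delta$ small in terms of $N$ and $A$, each $\ep_j$ small in terms of $\ep_{j+1}$, and $\ep$ smaller than all of them.

Suppose $\psi^j$ is given. Put $t'=t_j-\frac1{80N}$, and let $a$ have color $j+1$. The embedding $h=\psi_a^{-1}\psi^j$ is defined on $U_j(t_j)\cap B_a(\frac1{10})$ and moves points by at most $3\ep_j\rho_a$. Its domain contains the $\rho_a/(200N)$-neighborhood in $Y$ of the closure $K$ of $U_j(t')\cap B_a(t')$. Apply the deformation theorem in the chart (i), rescaled by $(A\rho_a)^{-1}$, using (\ref{ball}). We obtain a homeomorphism $H_a$ of $B_a(\frac1{10})$ that agrees with $h$ on $K$, has a controlled bi-Lipschitz constant, and moves points by at most $\ep_{j+1}\rho_a/4$.

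Let $\psi^{j+1}$ be $\psi^j$ on $U_j(t')$ and $\psi_aH_a$ on each such $B_a(t')$. These maps agree on overlaps. If two points of $U_{j+1}(t_{j+1})$ have the same image, they are so close that they lie in one set $B_b(t')$, where the map is injective. So $\psi^{j+1}$ is an embedding of $U_{j+1}(t_{j+1})$. Put $\psi=\psi^N$.

Finally, a point of $X\cap B(y,\rho(y)/1000)$ equals $\psi_a(w)$ for some $a$ and some $w\in B_a(\frac1{200})$. The map $\psi_a^{-1}\psi$ is close to the identity on $B_a(\frac1{40})$. By (\ref{ball}) and Brouwer's theorem, it takes the value $w$.
\stopp

Let sets $X_i$ converge to $Y$ in the Hausdorff sense on bounded sets. Call the sequence {\em tame at} $y\in Y$ if, for some $r$ and $L$, the sets $X_i\cap B(y,r)$ have $L$-charts for all large $i$.

\begin{lemma}\label{stab}
Let $X_i\to Y$ be tame at all points of a compact set $S\subset Y$, and let $\delta>0$. Then there are $L'$, $r>0$ and a subsequence for which a neighborhood of $S$ in $Y$ has $L'$-LIP embeddings into $X_i$ moving points by at most $\delta$. Their images contain all points of $X_i$ within distance $r$ of $S$.
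\end{lemma}

{\bf Proof.} Cover $S$ by finitely many balls in which the $X_i$ have $L$-charts $\chi_i$. Along a subsequence these converge to charts $\chi$ of $Y$. Let $\rho$ be a small constant. By (\ref{ball}), the maps $\chi_i^{-1}\chi$ are defined on $Y\cap B(y,\rho/2)$ for $y\in S$, and they tend to the identity. For large $i$ they satisfy condition (ii) of Lemma \ref{glue}.
\stopp

\section{Almost convex coordinates}

An {\em admissible sequence} consists of pointed $n$-manifolds $(M_i,p_i)$, numbers $R_i\to\infty$ and $\ep_i\to0$, a compact metric space $Q$, and smooth functions $f_{i,q}$, $q\in Q$, on $B(p_i,R_i)$. We require that $\inj M_i\ge R_i$, that $|\nabla f_{i,q}|=1$, and that in $B(p_i,R_i)$:

\smallskip
(A1) the derivative of $f_{i,q}$ along a shortest path never drops by more than $\ep_i$;

(A2) $|\nabla f_{i,q}-\nabla f_{i,q'}|\le|qq'|+\ep_i$;

(A3) every unit vector is within $\ep_i$ of some $\nabla f_{i,q}$.
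\smallskip

We work in balls $B(p_i,R)$ with $R$ fixed and $i$ large, and $o(1)$ is uniform on such balls. We pass to subsequences freely.

Let $|x_ip_i|$ and $s_i>0$ be bounded. Dividing the metrics and the functions by $s_i$ and taking $x_i$ as base points gives a new admissible sequence. We call it the {\em blow-up at} $(x_i,s_i)$.

Let $\B$ be the space of bounded functions $w=(w_q)_{q\in Q}$ with the sup norm and the pointwise order. Define
$$E_i(x)=\big(f_{i,q}(x)-f_{i,q}(p_i)\big)_{q\in Q}\in\B .$$
Given a shortest path from $x$ to $y$, apply (A3) at $y$ and then (A1). This gives $q$ such that $f_{i,q}$ has derivative at most $-1+2\ep_i$ along the whole path. Hence
\begin{equation}\label{iso}
(1-2\ep_i)|xy|\le\|E_i(x)-E_i(y)\|\le|xy|.
\end{equation}
We identify $B(p_i,R_i/2)$ with its image. By (A2) and the Arzel\`a--Ascoli theorem, a subsequence of these images converges on bounded sets to a set $Y$ of continuous functions, whose closed balls are compact. We call $Y$ the {\em limit} of the sequence.

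Let $\phi^q_t$ be the flow of $-\nabla f_{i,q}$. Its trajectories are geodesics.

\begin{lemma}\label{flow}
For $y\in Y$, $q\in Q$ and $t\ge0$ there is exactly one point $y'\in Y$ with $\|y'-y\|=t$ and $y'_q=y_q-t$. Denote it by $\phi^q_t(y)$. It is the limit of $\phi^{q_i}_t(x_i)$ whenever $x_i\to y$ and $q_i\to q$. It is continuous in $q$ and $1$-Lipschitz in $y$, and its coordinates are convex in $t$. Every point of $Y$ equals $\phi^q_t(y)$ for some $q$ and $t$.
\end{lemma}

{\bf Proof.} Write $f=f_{i,q}$. Let $\gamma\colon[0,t]\to M_i$ be a unit speed geodesic along which $f$ decreases by $t-e$. Then $\int|\gamma'+\nabla f|^2=2e$. By the first variation formula and (A1), the distance between $\gamma(\tau)$ and $\phi^q_\tau(x)$ has derivative at most $|\gamma'+\nabla f|+\ep_i$. Therefore
$$\dist(\gamma(t),\phi^q_t(x))\le\dist(\gamma(0),x)+\sqrt{2et}+\ep_it .$$
In the limit this gives uniqueness and the Lipschitz property. By (A2), every limit of points $\phi_t^{q_i}(x_i)$ has the two properties required of $y'$. Continuity in $q$ follows from uniqueness, and convexity from (A1). The last assertion follows from the proof of (\ref{iso}).
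\stopp

Fix a probability measure $\nu$ on $Q$ that is a sum of atoms and has full support. Put
$$\theta_Y(y,t)=\iint\frac{(\phi^q_t(y)-y)_{q'}}{t}\,d\nu(q)\,d\nu(q').$$
This is nondecreasing in $t$; let $\theta_Y(y,0)$ be its limit as $t\to0$. The same formula defines $\theta_i(x,t)$ on $M_i$, and $\theta_i(x,s)\le\theta_i(x,t)+\ep_i$ for $s\le t$. By Lemma \ref{flow}, these quantities are continuous under convergence when $t>0$.

A limit $C$ is a {\em cone} if $\phi^q_t(0)=tu^q$ for some unit vectors $u^q\in\B$. Then $C$ is the union of the rays $\R_+u^q$, and $\theta_C(0,t)$ is a constant $\theta(C)$.

For any limit $Y$, the vectors $(\phi^q_t(y)-y)/t$ converge monotonically as $t\to0$. So $(Y-y)/t$ converges to a cone $T_yY$ with $\theta(T_yY)=\theta_Y(y,0)$. If $x_i\to y$ and $s_i\to0$ slowly enough, the blow-up at $(x_i,s_i)$ has limit $T_yY$. We call such a blow-up {\em slow}.

\begin{lemma}\label{cone}
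Let the limit be a cone $C$. Put $W=\{v\in\B: C+v=C\}$; this is a finite-dimensional linear subspace. Let $Y$ be the limit of any blow-up.

{\rm (a)} We have $\theta_Y(y,t)\le\theta(C)$. If equality holds for some $y$ and some $t\ge0$, then $Y=y+C$.

{\rm (b)} If $u^q\in W$, then $-dE_i(\nabla f_{i,q})=u^q+o(1)$, and the derivative of $f_{i,q}$ along any shortest path is constant up to $o(1)$. Consequently $Y+W=Y$, and $\phi^q_t$ acts on $Y$ as translation by $tu^q$.
\end{lemma}

{\bf Proof.} Let $x_i\to y\in C$ and $q_i\to q$, and let $t_i>0$ be bounded. By (A1), the difference quotient of $E_i$ along $\phi^{q_i}$ over time $t_i$ is at most $\ep_i$ plus the quotient over a large fixed time $T$. The latter tends to $(\phi^q_T(y)-y)/T$, which is within $2\|y\|/T$ of $u^q$. Thus
\begin{equation}\label{upper}
\frac{E_i(\phi^{q_i}_{t_i}x_i)-E_i(x_i)}{t_i}\le u^q+o(1),\qquad -dE_i(\nabla f_{i,q_i}(x_i))\le u^q+o(1).
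\end{equation}

(a) The inequality follows from (\ref{upper}). In the case of equality, $\phi^q_\tau(y)=y+\tau u^q$ for all $q$ and all $\tau\ge t$. By convexity this extends to all $\tau\ge0$. So $Y=y+C$ by Lemma \ref{flow}.

(b) Let $z$ be a limit of vectors $-dE_i(\nabla f_{i,q}(x_i))$. Choose $q_i'\to q'$ with $\nabla f_{i,q_i'}=-\nabla f_{i,q}+o(1)$ at $x_i$. By (\ref{upper}), we have $z\le u^q$ and $-z\le u^{q'}$. Since $z_{q'}=1$, the unit vector $-u^q\in C$ has $q'$-coordinate $-1$. By uniqueness it equals $u^{q'}$. Hence $z=u^q$.

Now fix any $q'$ with $u^{q'}=-u^q$. What we have just proved and (\ref{iso}) give $\nabla f_{i,q}+\nabla f_{i,q'}=o(1)$. Applying (A1) to both functions proves the second assertion. The rest follows, since every unit vector of $W$ is some $u^q$.
\stopp

Suppose again that the limit is a cone. Choose $q_1,\dots,q_k$, $k\ge0$, so that the vectors $u^{q_a}$ lie in $W$ and are linearly independent. The common level set $N_i$ of the functions $f_{i,q_a}$ through $p_i$ is called a {\em slice}. Put $m=n-k$. For a set $Y\subset\B$, let $Y'$ be the part of $Y$ on which the coordinates $q_1,\dots,q_k$ vanish.

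\begin{lemma}\label{slice}
On bounded sets and for large $i$, the slice $N_i$ is a smooth $m$-manifold. Any $x,y\in N_i$ are joined in $N_i$ by a path of length $(1+o(1))|xy|$. The set $N_i\cap\overline B(y,t)$ is a smooth closed $m$-ball with boundary $N_i\cap\partial B(y,t)$.

If a blow-up centered on $N_i$ has limit $Y$, then the rescaled slices converge to $Y'$. The set $Y'$ is a geodesic space, and $Y=Y'\oplus{\rm span}(u^{q_1},\dots,u^{q_k})$.
\end{lemma}

{\bf Proof.} By Lemma \ref{cone}(b), the gradients $\nabla f_{i,q_a}$ are uniformly independent, and their Gram matrix tends to $(-u^{q_a}_{q_b})$. So $N_i$ is a manifold, and a point where the defining equations fail by $e$ is within $O(e)$ of $N_i$. This gives the convergence to $Y'$ and the splitting.

Along a shortest path between $x,y\in N_i$, each $f_{i,q_a}$ has derivative with mean zero. By Lemma \ref{cone}(b), this derivative is $o(1)$. So the gradient of $d_y|_{N_i}$ has length $1-o(1)$ away from $y$. Its flow gives the required paths. Moreover, $d_y^2|_{N_i}$ is a Morse function with one critical point, which gives the assertion about balls.
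\stopp

\section{Charts on slices}

\begin{lemma}\label{main}
If the limit of an admissible sequence is a cone, then every sequence of slices is tame at $0$.
\end{lemma}

Call a sequence of slices {\em wild} if $N_i\cap B(p_i,r_i)$ has no $L_i$-chart for some $r_i\to0$ and $L_i\to\infty$. If a sequence is not tame at a point, then a slow blow-up of a subsequence at that point is wild. By Lemma \ref{cone}(b), the rescaled $N_i$ are slices of this blow-up.

\medskip
{\bf Proof.} We use induction on $m$. For $m\le1$ the assertion follows from Lemma \ref{slice}. Let $m\ge2$, and suppose that there is a wild sequence.

\smallskip
1. {\em A minimal cone.} Consider all wild blow-ups of its subsequences at $(x_i,s_i)$, where $x_i\in N_i$, $|x_ip_i|\to0$, $s_i\to0$, and the limit is a cone. Such blow-ups exist. By a diagonal argument, one of them has a limit $C$ with the least value $\theta_*$ of $\theta$. From now on $M_i$ and $N_i$ denote this blow-up. Minimality has the following consequence.

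\smallskip
$(*)$ {\em For every $\eta>0$ there are $r,L$ such that, for large $i$, if $x\in N_i\cap B(p_i,100)$, $0<s\le1$ and $\theta_i(x,s)\le\theta_*-\eta$, then $N_i\cap B(x,rs)$ has an $L$-chart.}
\smallskip

Indeed, otherwise we get a wild blow-up with $\theta_Y(0,1)\le\theta_*-\eta$. A further slow blow-up contradicts minimality.

Call a blow-up {\em standard} if $x_i\in N_i\cap B(p_i,1)$ and $s_i\le1$. We consider two cases according to the space $W'=W\cap C'$.

If $W'\ne0$, complete the vectors $u^{q_a}$ to a basis of $W$ consisting of vectors $u^q$. The corresponding level sets have dimension less than $m$. By the inductive hypothesis and slow blow-up, there are $r,L$ such that, for large $i$, all balls of radius $r$ in these level sets with centers in $B(p_i,100)$ have $L$-charts. So for the limit $Y$ of any standard blow-up we have
\begin{equation}\label{split}
Y'=W'\oplus Y'',
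\end{equation}
where $Y''$ is the limit of the smaller slices. In $B(0,50)$, the sets $Y''$ have charts of uniform size and uniform constant.

\smallskip
2. {\em The cone $C'$ is bi-Lipschitz equivalent to $\R^m$.} If $W'\ne0$, then $C''$ has a chart at its vertex. Dilate this chart and pass to the limit. By (\ref{ball}), we get a bi-Lipschitz map of $C''$ onto a Euclidean space, and (\ref{split}) applies.

Let $W'=0$. The smooth spheres $\Sigma_i=N_i\cap\partial B(p_i,1)$ converge to $\Sigma=\{w\in C':\|w\|=1\}$. We show that they are tame at every $w\in\Sigma$.

Choose $q$ with $\phi^q_1(w)=0$. If $x_i\to w$, then $f_{i,q}$ decreases by $|x_ip_i|-o(1)$ along the shortest path from $x_i$ to $p_i$. By (A1), we get $\nabla f_{i,q}-\nabla d_{p_i}\to0$ at $x_i$. So in a slow blow-up at points of $\Sigma_i$ tending to $w$, we may replace $f_{i,q}$ by $d_{p_i}$. The sequence stays admissible, with smaller $R_i$, and its limit is still $T_wC$.

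Since $C$ is a cone, $T_wC$ is invariant under $\R w$ as well as under $W$. Its vector $u^q$ is $-w$, because $w_q=1$. This vector is independent of the $u^{q_a}$. Thus the $\Sigma_i$ become slices of dimension $m-1$, and the inductive hypothesis gives tameness.

By Lemma \ref{stab}, $\Sigma$ is bi-Lipschitz equivalent to some $\Sigma_i$, hence to $S^{m-1}$. Radial extension gives a bi-Lipschitz map of $C'$ onto $\R^m$ that preserves the norm.

\smallskip
3. {\em For every $\ep>0$ there is $\eta>0$ with the following property. If the limit $Y$ of a standard blow-up satisfies $\theta_Y(0,2)\ge\theta_*-\eta$, then there is a LIP embedding $C'\cap B(0,10)\to Y'$ moving points by at most $\ep$.} We do not claim any bound for its Lipschitz constants.

Suppose not, and take counterexamples $Y_j$ with $\theta_{Y_j}(0,2)\to\theta_*$. Any limit of the $Y_j$ is the limit of a standard blow-up. So $Y_j\to C$ by Lemma \ref{cone}(a).

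If $W'\ne0$, apply Lemma \ref{stab} to $Y_j''\to C''$ and take the sum with the identity of $W'$. This gives the required embedding, a contradiction.

Let $W'=0$. Suppose first that, for infinitely many $j$, some $y_j\in Y_j'\cap\overline B(0,11)$ satisfies $\theta_{Y_j}(y_j,1)=\theta_*$. Then $Y_j=y_j+C$. Every limit of the $y_j$ lies in $W'$, so $y_j\to0$, and translation by $y_j$ is the required map.

We may therefore assume, by $(*)$, that the blow-up defining $Y_j$ is tame at all points of $Y_j'\cap\overline B(0,11)$. Also, $\theta_C(w,1)<\theta_*$ for every $w\in C'\setminus\{0\}$, since otherwise $w\in W'$. Passing to the limit in $(*)$, we see that the sequence $Y_j'\to C'$ is tame at every such $w$ with $\|w\|\le10$.

Put $\tau=\ep/15$ and use Lemma \ref{stab} twice. For a large $j$ it gives a LIP embedding $\Phi$ into $Y_j'$ of a neighborhood of the annulus $\{4\tau\le\|w\|\le10\}\subset C'$. For this $j$ and a large $i$ it gives a LIP embedding $\Xi$ of a neighborhood of $Y_j'\cap\overline B(0,11)$ into the rescaled slice $N_i$. Both maps move points by at most $\tau$.

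By Lemma \ref{slice}, the ball of radius $20$ about the base point in this slice is diffeomorphic to $\R^m$, and the concentric ball $D$ of radius $8\tau$ is a smooth disk in it. We may assume that $D$ lies in the image of $\Xi$. The map $\Xi\Phi$ sends the sphere $\|w\|=5\tau$ into $D$. So the bounded component of the complement of the image sphere lies in $D$. The image of the connected set $\{5\tau<\|w\|\le10\}$ leaves $D$, so it lies in the other component.

Identify $C'$ with $\R^m$ as in step 2. Replace $\Xi\Phi$ on $\|w\|\le5\tau$ by the extension given by the Schoenflies theorem, and compose with $\Xi^{-1}$. We get a LIP embedding that moves points by at most $15\tau=\ep$. This is a contradiction.

\smallskip
4. {\em The shear.} Let $\ep>0$ be small; it will be fixed in step 6. The constants in $O(\ep)$ will depend only on $C$ and the slice. Put
$$Z_i=\{(z,r):\ z\in N_i\cap B(p_i,1),\ 0<r\le1,\ \theta_i(z,r)\ge\theta_*-\eta\}.$$
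Choose $\eta$ so small that step 3 applies and that, for large $i$ and all $(z,r),(z',r')\in Z_i$:

\smallskip
(i) if $r\le s\le4$, $x\in N_i$ and $|xz|\le3s$, then $\dist(E_i(x)-E_i(z),C')\le\ep s$;

(ii) $\dist(E_i(z')-E_i(z),W')\le\ep(|zz'|+r+r')$.
\smallskip

This is possible by Lemma \ref{cone}(a). If (i) failed with $\eta\to0$ and $i\to\infty$, the blow-up at $(z,s)$ would still have limit $C$, a contradiction. For (ii), blow up at $z$ with $s=|zz'|+r+r'$. The limit is both $C$ and $y'+C$, where $y'$ is the limit of $z'$. So $y'\in W'$.

Fix a bounded linear projection $\pi\colon\B\to W'$. Put $a(z)=\pi E_i(z)$ and $b(z)=E_i(z)-a(z)$. By (ii) and (\ref{iso}), there is $\ep_1=O(\ep)$ such that
$$\|b(z)-b(z')\|\le\ep_1\big(\|a(z)-a(z')\|+r+r'\big).$$
Define $\sigma\colon W'\to\B$ coordinatewise by
$$\sigma(v)_q=\inf_{(z,r)\in Z_i}\big\{b(z)_q+\ep_1(\|v-a(z)\|+r)\big\}.$$
Then $\sigma$ is $\ep_1$-Lipschitz, and $\|\sigma(a(z))-b(z)\|\le\ep_1r$ for $(z,r)\in Z_i$. Hence the map $F=E_i-\sigma\circ\pi\circ E_i$ is $2$-bi-Lipschitz, and
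\begin{equation}\label{shear}
\|F(x)-a(z)-(E_i(x)-E_i(z))\|\le O(\ep)(r+|xz|)\qquad\text{for }(z,r)\in Z_i .
\end{equation}
Put
$$X=F(N_i\cap\overline B(p_i,100)),\qquad \rho(w)=\inf_{(z,r)\in Z_i}\{\|w-a(z)\|+r\}.$$
The function $\rho$ is $1$-Lipschitz on $\B$. For each fixed $r\le1$ we have $(p_i,r)\in Z_i$ when $i$ is large. So $\rho(0)\to0$ and $F(p_i)\to0$.

Since $C'+a(z)=C'$, it follows from (i) and (\ref{shear}) that
\begin{equation}\label{near}
\dist(x,C')\le O(\ep)\rho(x)\qquad\text{for }x\in X,\ \|x\|\le1.
\end{equation}
By Lemma \ref{slice}, any two such points at distance $d$ are joined in $X$ by a path of length at most $8d$.

\smallskip
5. {\em Local embeddings.} Let $S=\{w\in C':\|w\|\le\frac1{10},\ \rho(w)>0\}$. We claim that for some $L$ and all large $i$, condition (ii) of Lemma \ref{glue} holds at every $w\in S$, with $C'$ in place of $Y$ and $O(\ep)$ in place of $\ep$.

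Otherwise there are points $w_i$ at which it fails with constants $L_i\to\infty$. Put $s_i=\rho(w_i)\le\frac15$, and choose $(z_i,r_i)\in Z_i$ with $\|w_i-a(z_i)\|+r_i\le2s_i$. The blow-up at $(z_i,s_i)$ is standard, and its limit satisfies $\theta_Y(0,2)\ge\theta_*-\eta$. Let $\psi_0$ be the embedding from step 3, and let $v=\lim(w_i-a(z_i))/s_i$.

This blow-up is tame at each $y\in Y'\cap\overline B(v,0.7)$. Indeed, let $x_i\in N_i$ converge to $y$ in the blow-up. By (\ref{shear}), we have $\|F(x_i)-w_i\|\le\frac34s_i$. Hence $\rho(F(x_i))\ge s_i/4$ and $|x_ip_i|<1$. If $(x_i,s_i/10)$ belonged to $Z_i$, we would have $\rho(F(x_i))\le(1+\ep_1)s_i/10$. Thus $\theta_i(x_i,s_i/10)<\theta_*-\eta$, and $(*)$ applies.

Lemma \ref{stab} now gives embeddings $\Phi_i$ of a neighborhood of $Y'\cap\overline B(v,0.7)$ into the rescaled $N_i$. They have a uniform LIP constant and move points by at most $\ep$. Put
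$$\psi_{w_i}(w)=F\circ\Phi_i\circ\psi_0\Big(\frac{w-a(z_i)}{s_i}\Big),\qquad w\in C'\cap B(w_i,0.6s_i).$$
Since $\psi_0$ is one fixed map, these embeddings have a uniform LIP constant. By (\ref{shear}), they move points by at most $O(\ep)s_i$.

Let $x\in X\cap B(w_i,s_i/4)$, and let $w$ be a nearest point of $C'$. By (\ref{near}), the points $x$ and $\psi_{w_i}(w)$ are joined in $X$ by a path of length $O(\ep)s_i$. This path misses the image of the sphere of radius $s_i/2$ about $w_i$. So it stays in the image of the corresponding open ball. Thus condition (ii) holds at $w_i$, and the claim is proved.

\smallskip
6. {\em Gluing.} By step 2, condition (i) of Lemma \ref{glue} holds for $C'$ with a fixed constant $A$. Take $\delta=10^{-4}$. Fix $\ep$ so small that Lemma \ref{glue} applies and the constant $O(\ep)$ in (\ref{near}) is less than $\delta$. We get an $L'$-LIP embedding $\psi$ of a neighborhood of $S$ into $X$, where $L'$ does not depend on $i$.

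Define $\Psi\colon X\cap B(0,\frac1{20})\to C'$ by $\Psi(x)=\psi^{-1}(x)$ if $\rho(x)>0$, and by $\Psi(x)=x$ if $\rho(x)=0$. Both definitions make sense by (\ref{near}), and $\|\Psi(x)-x\|\le2\delta\rho(x)$.

Let $x,x'\in X\cap B(0,\frac1{100})$ and $d=\|x-x'\|$. If $d\ge\rho(x)/100$, then $\|\Psi(x)-\Psi(x')\|$ differs from $d$ by at most $402\,\delta d<d/2$.

Suppose that $d<\rho(x)/100$. Then $\rho$ is positive on a path of length at most $8d$ from $x$ to $x'$ in $X\cap B(0,\frac1{20})$. So $\|\Psi(x)-\Psi(x')\|\le8L'd$. Also, a shortest path in $C'$ from $\Psi(x)$ to $\Psi(x')$ has length at most $\rho(x)/50$, so it lies in $S$. Hence $d\le L'\|\Psi(x)-\Psi(x')\|$.

Thus $\Psi\circ F$ embeds $N_i\cap B(p_i,\frac1{300})$ into $C'\cong\R^m$ with a bi-Lipschitz constant independent of $i$. The image is open by invariance of domain. This contradicts wildness.
\stopp

{\bf Proof of Theorem \ref{local} for $\mu$-convex manifolds.} Suppose that $(M_i,p_i)$ satisfy the hypotheses and that $B(p_i,i^{-3})$ has no $i$-chart. We use Croke's inequality \cite[Proposition 14]{Cr}:
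\begin{equation}\label{croke}
\vol B(x,r)\ge c_nr^n\qquad\text{for }r\le\tfrac12\inj M .
\end{equation}
It shows that the spheres $Q_i=\partial B(p_i,1)$ are uniformly totally bounded. So we may assume that they converge to a compact space $Q$.

Let $x\in B(p_i,\frac14)$, $q,q'\in Q_i$ and $t\le\frac14$. On the initial segment of length $t$ of the shortest path from $x$ to $q'$, the function $d_q$ decreases by at least $t-2|qq'|$. By $\mu$-convexity, its derivative at $x$ is at most $-1+2|qq'|/t+\mu(t)$. That is,
$$|\nabla d_q-\nabla d_{q'}|^2\le4|qq'|/t+2\mu(t).$$
Hence $|\nabla d_q-\nabla d_{q'}|\le\varpi(|qq'|)$ for a fixed concave increasing modulus of continuity $\varpi$. Replace the metrics of $Q_i$ and $Q$ by their compositions with $\varpi$. Every unit vector at $x$ equals $\nabla d_q(x)$ for some $q\in Q_i$, because geodesics of length $4$ are minimizing.

Multiply the metric of $M_i$ by $i^2$ and put $R_i=i$. Let $f_{i,q}$ be the distance function from the image of $q$ under a Gromov--Hausdorff approximation $Q\to Q_i$. This is an admissible sequence, and it is not tame at $0$. A slow blow-up contradicts Lemma \ref{main} with $k=0$.
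\stopp

\section{Surfaces without conjugate points}

Here $K$ is the Gaussian curvature, and integrals are taken with respect to area.

\begin{lemma}\label{obstacle}
Let $M$ be a complete surface conformally equivalent to $\mathbb C$. Suppose that
\begin{equation}\label{ricc}
K=-\tfrac12\big(\Delta w+|\nabla w|^2\big)
\end{equation}
for a smooth function $w$ with $\mathcal E=\int|\nabla w|^2<\infty$. Then the upper bound in {\rm(\ref{est})} holds with $\Theta=1+\mathcal E/4\pi$.
\end{lemma}

{\bf Proof.} We may assume that $\mathcal E>0$. Define $T$ by $e^{8T}=1+\mathcal E/4\pi\beta$. Minimize
$$\int\big(|\nabla b|^2-\nabla w\cdot\nabla b+|\nabla w|^2\,b\big)$$
over all functions $b$ with $0\le b\le T$ and $\nabla b\in L^2$. A minimizer exists by weak lower semicontinuity. By (\ref{ricc}), it solves the obstacle problem for the equation $-\Delta b=K$ with constant obstacles $0$ and $T$.

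By the regularity theory for this problem \cite[Chapter 1]{Fr}, we have $b\in W^{2,p}_{loc}$ for all $p<\infty$. The function $\hat K=K+\Delta b$ vanishes almost everywhere on $\{0<b<T\}$. It is nonnegative on $\{b=T\}$ and nonpositive on $\{b=0\}$. Put $\omega^\pm=\int\hat K^\pm$.

Since $M$ is conformally $\mathbb C$, there are compactly supported cutoff functions $\chi_j\uparrow1$ with $\|\nabla\chi_j\|_2\to0$. For a bounded function $f$ with $\nabla f\in L^2$, integration by parts gives
$$\lim_j\int\hat Kf\chi_j=\int\Big(\big(\tfrac12\nabla w-\nabla b\big)\cdot\nabla f-\tfrac12|\nabla w|^2f\Big).$$
The choices $f=b$ and $f=T-b$ show that $\omega^\pm$ are finite. The choices $f=1$ and $f=e^{8b}$ give
$$\omega^+-\omega^-=-\tfrac12\mathcal E,\qquad e^{8T}\omega^+-\omega^-=-\tfrac12\int e^{8b}\,|\nabla w-4\nabla b|^2\le0 .$$
Therefore $\omega^+\le2\pi\beta$ and $\omega^-\le\frac12\mathcal E+2\pi\beta$.

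Let $g$ be the metric of $M$. The metric $e^{T-2b}g$ is within Lipschitz distance $T/2$ of $g$. It defines a complete Alexandrov surface whose curvature measure is $\hat K$ times the area of $g$; see \cite{Resh}. It remains to apply (\ref{BL}).
\stopp

\begin{lemma}\label{hopf}
Let $M$ be a surface with $\inj M\ge2R$, where $R\le\infty$. Then {\rm(\ref{ricc})} has a smooth solution $w$ on $B(p,R)$. For $r<R$ put $\alpha(r)=r^{-2}\vol B(p,r)$ and $\varphi=\max\{1-d_p/r,0\}$. Then
\begin{equation}\label{area}
\int\varphi^2|\nabla w|^2-2\int\varphi\,\nabla\varphi\cdot\nabla w=4\alpha(r)-4\pi,\qquad \int\varphi^2|\nabla w|^2\le11\alpha(r).
\end{equation}
\end{lemma}

{\bf Proof.} Let $f$ be smooth with compact support in $B(p,r)$. Every geodesic chord of this disk is minimizing, so the index form gives $\int(\dot f^2-Kf^2)\,dt\ge0$ along it. Integrate over all chords by Santal\'o's formula. The mean of $\dot f^2$ over the unit circle is $\frac12|\nabla f|^2$, so
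$$\int|\nabla f|^2\ge2\int Kf^2 .$$
Thus $-\Delta-2K$ is nonnegative on $B(p,R)$. It follows that the equation $\Delta h+2Kh=0$ has a positive solution there; see \cite[Theorem 1]{FS}, whose proof does not use completeness. Put $w=\ln h$.

Let $\ell(t)$ be the length of $\partial B(p,t)$. Then $\ell''(t)=-\int_{\partial B(p,t)}K$, $\ell(0)=0$ and $\ell'(0)=2\pi$. Two integrations by parts give $\int K\varphi^2=2\pi-2\alpha(r)$. Multiplying (\ref{ricc}) by $\varphi^2$ and integrating, we get the identity in (\ref{area}). The inequality follows from it by the Cauchy--Schwarz inequality, since $\|\nabla\varphi\|_2^2=\alpha(r)$.
\stopp

{\bf Proof of Theorem \ref{plane}.} An $L$-bi-Lipschitz map onto $\R^2$ gives $\vol B(p,r)\le\pi L^4r^2$. This proves the lower bound and the necessity of the condition.

Let $\Theta<\infty$, and use Lemma \ref{hopf} with $R=\infty$. The inequality in (\ref{area}) gives $\mathcal E<\infty$. The identity then shows that $\alpha(r)$ is bounded. So $M$ has quadratic area growth and is conformally $\mathbb C$. Moreover, as $r\to\infty$, the fields $\varphi\nabla\varphi$ are bounded in $L^2$ and tend to zero uniformly. Hence the second integral in the identity tends to zero, and $\mathcal E=4\pi(\Theta-1)$. Now apply Lemma \ref{obstacle}.
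\stopp

{\bf Proof of Theorem \ref{local} for $n=2$.} In this proof $C$ denotes constants depending only on $V$. Use Lemma \ref{hopf} with $R=2$. Taking $r=1$ gives $\int_{B(p,1/2)}|\nabla w|^2\le44V$. The identity in (\ref{area}) then gives $\vol B(p,r)\le Cr^2$ for all $r\le\frac12$.

Map $B(p,\frac12)$ conformally onto the unit disk so that $p$ goes to $0$, and write the metric as $e^{2u}|dz|^2$. By the area bound, a logarithmic cutoff shows that the capacity of $B(p,c)$ in the disk is at most $C/\ln(1/2c)$. On the other hand, the capacity of a connected set joining $0$ to the circle $|z|=\frac18$ is at least an absolute constant. So $B(p,c)\subset\{|z|<\frac18\}$ for some $c=c(V)>0$.

For the rest of the proof, derivatives and integrals are Euclidean. Let $\overline w$ be the mean of $w$ over the unit disk. Let $\chi$ be a fixed smooth cutoff supported in this disk and equal to $1$ on $|z|\le\frac12$. Put
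$$w_1=\chi\,(w-\overline w),\qquad u_1(z)=\frac12w_1(z)+\frac1{4\pi}\int\ln|z-\zeta|\;|\nabla w_1(\zeta)|^2\,d\zeta .$$
By Poincar\'e's inequality, $\int|\nabla w_1|^2\le C$. The metric $g_1=e^{2u_1}|dz|^2$ on $\mathbb C$ is complete and satisfies (\ref{ricc}) with $w_1$ in place of $w$. By Lemma \ref{obstacle}, it is $C$-bi-Lipschitz equivalent to the plane.

The function $h=u-u_1$ is harmonic on $|z|<\frac12$. Over the unit disk we have $\int|u_1|\le C$, and $\int e^{2u_1}\le C$ by Trudinger's inequality. Since $\int e^{2u}\le V$, the mean value property and Jensen's inequality give $h\le C$ on $|z|\le\frac38$. By (\ref{croke}), the integral of $e^{2u}$ over $|z|<\frac18$ is at least $c_2c^2$. So $h\ge-C$ at some point of this disk. By Harnack's inequality, $|h|\le C$ on $|z|\le\frac14$.

Thus the two Riemannian metrics are uniformly comparable on $B(p,c)$. Hence their distance functions are uniformly comparable on a smaller ball, whose radius depends only on $V$.
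\stopp

\section{From local charts to global maps}

{\bf Proof of Theorem \ref{closed}.} By (\ref{croke}), the class $\mathcal M$ is precompact in the Gromov--Hausdorff topology. By Theorem \ref{local}, applied after rescaling, all balls of a fixed radius in its members have charts with a fixed constant.

Let $M_i\to Y$, and realize this convergence in a common metric space. Lemma \ref{stab} with $S=Y$ gives, along a subsequence, $L'$-LIP homeomorphisms $Y\to M_i$. Both spaces are length spaces, so $d_L(M_i,Y)\le\ln L'$. The argument applies to every subsequence, and therefore $\limsup d_L(M_i,Y)<\infty$. In particular, every sequence in $\mathcal M$ has a subsequence of one bi-Lipschitz type. So there are finitely many types.

Suppose that $M_i,\tilde M_i\in\mathcal M$ are diffeomorphic and that $d_L(M_i,\tilde M_i)\to\infty$. We may assume that $M_i\to Y$ and $\tilde M_i\to\tilde Y$. Using one large index $i$, we get $d_L(Y,\tilde Y)<\infty$. Then $d_L(M_i,\tilde M_i)$ is bounded by the triangle inequality, a contradiction.
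\stopp

{\bf Proof of Theorem \ref{focal}.} Here $\conv M=\infty$. Apply Theorem \ref{local} to suitable rescalings of $M$. We get $L(n,V)$-charts on balls $B(p,r_j)$ with $r_j\to\infty$, and we may assume that they send $p$ to $0$. A subsequence converges to a bi-Lipschitz embedding of $M$, which is onto $\R^n$ by (\ref{ball}).
\stopp

{\bf Final remarks: the injectivity radius in higher dimensions.}

We have not proved that, for $n\ge3$, the convexity radius in Theorem \ref{closed} can be replaced by the injectivity radius, and we know no counterexample. The argument of Section 5 uses conformal coordinates and the formula for $\ell''$, which are special to surfaces. The argument of Sections 3 and 4 needs the one-sided condition (A1). By Theorem \ref{local}, a sequence of manifolds with $\inj\ge4$, bounded volume and no uniform charts cannot be $\mu$-convex for any single modulus $\mu$.

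For $n\ge3$ our constants come from compactness and are not explicit. For surfaces we do not know whether the coefficient $\frac9{16}$ after Theorem \ref{plane} can be lowered to $\frac12$, its value in (\ref{BL}).

\begin{thebibliography}{GPW}

\bibitem[AC]{AC} M. Anderson and J. Cheeger, \textit{$C^\alpha$-compactness for manifolds with Ricci curvature and injectivity radius bounded below}, J. Differential Geom. \textbf{35} (1992), 265--281.

\bibitem[BE]{BE} V. Bangert and P. Emmerich, \textit{Area growth and rigidity of surfaces without conjugate points}, J. Differential Geom. \textbf{94} (2013), 367--385.

\bibitem[BeB]{BeB} A. Belenkiy and Yu. Burago, \textit{Bi-Lipschitz equivalent Alexandrov surfaces, I}, St. Petersburg Math. J. \textbf{16} (2005), 627--638.

\bibitem[BHS]{BHS} M. Bonk, J. Heinonen and E. Saksman, \textit{The quasiconformal Jacobian problem}, Contemp. Math. \textbf{355} (2004), 77--96.

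\bibitem[BL]{BL} M. Bonk and U. Lang, \textit{Bi-Lipschitz parameterization of surfaces}, Math. Ann. \textbf{327} (2003), 135--169.

\bibitem[Bur]{Bur} Yu. Burago, \textit{Bi-Lipschitz equivalent Alexandrov surfaces, II}, St. Petersburg Math. J. \textbf{16} (2005), 943--960.

\bibitem[Ch]{Ch} J. Cheeger, \textit{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. \textbf{92} (1970), 61--74.

\bibitem[Cr]{Cr} C. Croke, \textit{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 419--435.

\bibitem[Di]{Di} J. Dibble, \textit{The convexity radius of a Riemannian manifold}, Asian J. Math. \textbf{21} (2017), 169--174.

\bibitem[DS]{DS} S. Donaldson and D. Sullivan, \textit{Quasiconformal 4-manifolds}, Acta Math. \textbf{163} (1989), 181--252.

\bibitem[Fr]{Fr} A. Friedman, \textit{Variational Principles and Free-Boundary Problems}, Wiley, 1982.

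\bibitem[FS]{FS} D. Fischer-Colbrie and R. Schoen, \textit{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem[GPW]{GPW} K. Grove, P. Petersen and J.-Y. Wu, \textit{Geometric finiteness theorems via controlled topology}, Invent. Math. \textbf{99} (1990), 205--213; erratum, \textbf{104} (1991), 221--222.

\bibitem[Hop]{Hopf} E. Hopf, \textit{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. USA \textbf{34} (1948), 47--51.

\bibitem[JN]{JN} W. Jiang and A. Naber, \textit{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021), 107--222.

\bibitem[Kap]{Kap} V. Kapovitch, \textit{Perelman's stability theorem}, Surveys in Differential Geometry \textbf{11} (2007), 103--136.

\bibitem[LN1]{LN1} A. Lytchak and K. Nagano, \textit{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. \textbf{29} (2019), 295--342.

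\bibitem[LN2]{LN2} A. Lytchak and K. Nagano, \textit{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. \textbf{24} (2022), 137--165.

\bibitem[LV]{LV} J. Luukkainen and J. V\"ais\"al\"a, \textit{Elements of Lipschitz topology}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{3} (1977), 85--122.

\bibitem[Nag]{Nag} K. Nagano, \textit{Asymptotic geometric regularity of CAT(0) spaces}, arXiv:2602.20533.

\bibitem[Resh]{Resh} Yu. Reshetnyak, \textit{Two-dimensional manifolds of bounded curvature}, in: Geometry IV, Encyclopaedia Math. Sci. \textbf{70}, Springer, 1993, 3--163.

\bibitem[Sul]{Sul} D. Sullivan, \textit{Hyperbolic geometry and homeomorphisms}, in: Geometric Topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem[TV]{TV} P. Tukia and J. V\"ais\"al\"a, \textit{Lipschitz and quasiconformal approximation and extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{6} (1981), 303--342.

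\end{thebibliography}
\end{document}
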